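\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Duality and Heat flow: optimal rates and stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Heat flow contracts the deficit in the functional Blaschke-Santal\'o inequality, for every log-concave function and uniformly in the dimension, and we find the optimal exponent of decay. We also prove that the deficit is at least a quarter of the relative entropy to the Gaussian family. This gives stability with a universal constant, for functions and for convex bodies, without symmetry.
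\end{abstract}

\maketitle

\section{Introduction}

This paper has two aims. The first is to determine how fast the functional volume product increases along Heat flow. The second, which is needed for the first, is to prove a stability estimate for the Blaschke-Santal\'o inequality that does not depend on the dimension.

We start with the inequality itself. The polar of $f=e^{-\phi}:\R^n\to[0,\infty)$ is $f^\circ=e^{-\phi^\ast}$, where $\phi^\ast(y)=\sup_x\,(x\cdot y-\phi(x))$. When $0<\int f<\infty$, the theorem of Ball and of Artstein-Avidan, Klartag and Milman~\cite{AKM} reads
\[
M(f):=\int f\cdot\inf_{z\in\R^n}\int f(\cdot-z)^\circ\le(2\pi)^n,
\]
with equality for Gaussian functions. For even $f$ the infimum is attained at $z=0$. We normalize $f$ to be a probability density, identify it with the corresponding measure, and study
\[
\delta(f):=\log\frac{(2\pi)^n}{M(f)}\qquad\text{and}\qquad
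\D(f):=\frac12\log\det(2\pi e\Cov f)-h(f),
\]
where $h(f)=-\int f\log f$. Thus $\D(f)$ is the relative entropy of $f$ with respect to the Gaussian density with the same mean and covariance. Both quantities are affine invariant.

Let $X$ have density $f$ and let $Z$ be an independent standard Gaussian vector. The Heat evolution $P_tf$ is the density of $X+\sqrt{2t}\,Z$, and the Fokker-Planck evolution $Q_tf$ is that of $e^{-t}X+\sqrt{1-e^{-2t}}\,Z$. Nakamura and Tsuji~\cite{NT} discovered that $M$ increases along these flows for even $f$, and Cordero-Erausquin, Fradelizi and Langharst~\cite{CFL} removed the symmetry. Cordero-Erausquin, Gozlan, Nakamura and Tsuji~\cite{CGNT} found the equation satisfied by the polar. They deduced that the increase is strict when $\phi$ is even, convex, super-linear and not quadratic. These results give no rate.

We shall prove (Theorem~\ref{thm:flow}) that for every log-concave density $f$,
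\begin{equation}\label{eq:intro1}
\delta(P_tf)\le\min\{r^c,\,Cr^3\}\,\delta(f),\qquad r=\frac{\sigma^2}{\sigma^2+2t},
\end{equation}
where $\sigma^2$ is the largest eigenvalue of $\Cov f$ and $c,C>0$ are universal constants. For even $f$, the factor $r^3$ improves to $r^4$. The exponents $3$ and $4$ are optimal, and log-concavity cannot be dropped. When $f$ is isotropic (centered, with identity covariance), this says that $\delta(Q_tf)\le\min\{e^{-2ct},Ce^{-6t}\}\,\delta(f)$, with $e^{-8t}$ in the even case.

Our second result (Theorem~\ref{thm:stab}) is that for every log-concave density,
\begin{equation}\label{eq:intro2}
\delta(f)\ge\tfrac14\,\D(f).
\end{equation}
The best constant here is at most $1$; we do not determine it. Stability of the Blaschke-Santal\'o inequality was established by B\"or\"oczky~\cite{Bor} for bodies and by Barthe, B\"or\"oczky and Fradelizi~\cite{BBF} for functions, with exponents depending on $n$. Recently B\"or\"oczky, Patsalos and Saroglou~\cite{BPS} reached the optimal exponent $2$ for the symmetric difference, for centrally symmetric bodies and with a constant depending on $n$. From~\eqref{eq:intro2} we obtain this exponent for all convex bodies, with the constant $1/8$ (Corollary~\ref{cor}).

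Besides the evolution formula of~\cite{CGNT}, our main tool is the moment map~\cite{CEK,Kl}, used as in the work of Chen and Klartag~\cite{ChK} and Letwin~\cite{Let} on thin shells. The bounds with exponents $3$ and $4$ also rely on the recent solution of the Kannan-Lov\'asz-Simonovits conjecture~\cite{BaKa,BKL,SZ}. The bound $r^c$ and inequality~\eqref{eq:intro2} do not.

\section{Moment map and Legendre transform}

The letters $c,C,c_1$ denote positive universal constants; $c$ and $C$ may change from line to line. For matrices, $|\cdot|$ is the Hilbert-Schmidt norm and $\Var$ is the sum of the variances of the entries. If $u$ is $C^1$ and $H$ is a smooth field of symmetric matrices with eigenvalues $\lambda_i$, then in an eigenbasis at the point under consideration
\begin{equation}\label{eq:DK}
(\partial_k u(H))_{ij}=u[\lambda_i,\lambda_j]\,(\partial_kH)_{ij},
\end{equation}
where $u[\lambda,\lambda']$ is the average of $u'$ between $\lambda$ and $\lambda'$. We shall use the Brascamp-Lieb inequality~\cite{BL}: for a probability measure $\mu=e^{-V}$ with $D^2V>0$,
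\begin{equation}\label{eq:BL}
\Var_\mu u\le\int(D^2V)^{-1}\nabla u\cdot\nabla u\,d\mu .
\end{equation}

We call $V:\R^n\to\R$, and also $e^{-V}$, \emph{regular} if $V$ is smooth, $a\,\Id\le D^2V\le b\,\Id$ for some $0<a\le b$, and each derivative of $V$ of order at least $3$ is bounded. Let $\mathcal U$ be the larger class of convex functions that satisfy such two-sided Hessian bounds in the sense of distributions. For a regular density $\mu$ with barycenter $m$, put
\begin{equation}\label{eq:S}
S(\mu):=\inf_{\chi\in\mathcal U}\Big\{\int\chi\,d\mu-\log\int e^{-\chi^\ast(y)+m\cdot y}\,dy\Big\}.
\end{equation}
A change of variables shows that $S-h$ is affine invariant. The following is essentially known, and a proof is given in the Appendix.

\begin{fact}\label{fact}
\begin{enumerate}
\item[(a)] The Legendre transform of a regular function is regular. If $f$ is a regular density, so is $P_tf$, with bounds that are locally uniform in $t\ge0$.
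\item[(b)] Every log-concave density $f$ is an $L^1$ limit of regular densities, which are even if $f$ is. If log-concave densities $f_k$ tend to $f$ in $L^1$, then their moments, $h(f_k)$ and $\delta(f_k)$ tend to those of $f$. If moreover $f$ is centered, then $\int f_k^\circ\to\int f^\circ$.
\item[(c)] Let $\mu=e^{-V}$ be a centered regular density with $a\,\Id\le D^2V\le b\,\Id$. There is a smooth $\Psi$, with $b^{-1}\Id\le D^2\Psi\le a^{-1}\Id$ and derivatives of polynomial growth, such that $\eta=e^{-\Psi}$ is a centered probability density and $\nabla\Psi$ pushes $\eta$ forward to $\mu$. The infimum in~\eqref{eq:S} is attained at $\chi=\Psi^\ast$.
\end{enumerate}
\end{fact}

Let $\mu,\Psi,\eta$ be as in (c). In this section and the next, $\E$ is integration against $d\eta(y)$, derivatives are taken in $y$, and
\[
x=\nabla\Psi(y),\qquad\tau=D^2\Psi(y),\qquad H=(D^2V)(x).
\]
Thus $x$ has law $\mu$. Polynomial growth justifies all the integrations by parts below. In particular $\E\,\partial_iu=\E\,x_iu$, so that $\E\tau=\Cov\mu$ and $\E\,x\otimes y=\Id$. The transport equation is
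\begin{equation}\label{eq:MA}
\log\det\tau=V(x)-\Psi(y).
\end{equation}
Following~\cite{Kl,Kol}, set $\Gamma(u,v)=\tau^{-1}\nabla u\cdot\nabla v$, $\Gamma(u)=\Gamma(u,u)$ and
\[
Lu=\Tr(\tau^{-1}D^2u)-(\nabla V)(x)\cdot\nabla u .
\]
The cofactor matrix of $\tau$ is divergence free, so~\eqref{eq:MA} gives $\E\,uLv=-\E\,\Gamma(u,v)$. Differentiating~\eqref{eq:MA} once and twice gives
\begin{equation}\label{eq:Ltau}
Lx=-x,\qquad L\tau+\tau=\tau H\tau+N,\qquad N_{kl}:=\Tr(\tau^{-1}\partial_k\tau\,\tau^{-1}\partial_l\tau).
\end{equation}

The first inequality below is due to Chen and Klartag~\cite{ChK} for $A=\Id$ and to Letwin~\cite{Let} in general; see also~\cite{Biz}. We reproduce the argument because the second inequality uses a term that is discarded there.

\begin{proposition}\label{prop:moment}
Let $\mu=e^{-V}$ be regular and isotropic, and let $B=\int(D^2V)^{-1}d\mu$. Then
\begin{equation}\label{eq:Letwin}
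\E\Tr(\tau A\tau A)\le2|A|^2
\end{equation}
for every symmetric matrix $A$, and
\begin{equation}\label{eq:BLstab}
\D(\mu)\le9\log\det B .
\end{equation}
\end{proposition}

\begin{proof}
Assume at first only that $\mu$ is centered. Multiplying the equation for $\tau$ in~\eqref{eq:Ltau} by $\tau$, we get
\[
\E|\tau|^2=\E\sum_{i,j}\Gamma(\tau_{ij})+\E\Tr(\tau N)+\E\Tr(\tau^3H).
\]
In an eigenbasis of $\tau$, put $g_{ijk}=(\partial_{ijk}\Psi)^2/(\lambda_i\lambda_j\lambda_k)$, which is symmetric in its indices. Then
\[
\Tr(\tau N)=\sum g_{ijk}\lambda_k^2\ge\sum g_{ijk}\lambda_i\lambda_j=\sum\Gamma(\tau_{ij}).
\]
By~\eqref{eq:BL} for $\eta$, the expectation of the last sum is at least $\Var\tau$. Hence
\begin{equation}\label{eq:CK}
\Var\tau+\E\Tr(\tau^3H)\le|\Cov\mu|^2 .
\end{equation}
Now let $\mu$ be isotropic. For $A>0$, apply~\eqref{eq:CK} to the image of $\mu$ under $A^{1/2}$. This replaces $\tau$ by $A^{1/2}\tau A^{1/2}$ and yields~\eqref{eq:Letwin}. The case $A\ge0$ follows by continuity. In general, if $A$ is diagonal with entries $a_i$, then $\Tr(\tau A\tau A)=\sum a_ia_j\tau_{ij}^2\le\sum|a_i||a_j|\tau_{ij}^2$, and we are back to that case.

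We turn to~\eqref{eq:BLstab}. Let $\beta=\E\Tr N$. By~\eqref{eq:Ltau}, $\E\,\tau H\tau=\Id-\E N$. Expanding
$\E\,(\tau-B^{-1}H^{-1})H(\tau-H^{-1}B^{-1})\ge0$ gives $\E\,\tau H\tau\ge B^{-1}$, so
\begin{equation}\label{eq:beta}
\beta\le\Tr(\Id-B^{-1})\le\log\det B .
\end{equation}
Next, $\E\Tr(\tau H)=\E\dv[(\nabla V)(x)]=\E\,x\cdot(\nabla V)(x)=n$ and $\E\Tr(\tau^2H)=n-\beta$. Since $\tau^3\ge2\tau^2-\tau$ and $H\ge0$, we have $\E\Tr(\tau^3H)\ge n-2\beta$. Thus~\eqref{eq:CK} gives
\[
\Var\tau\le2\beta .
\]

We control $\log\tau$ by an idea of Klartag and Kolesnikov~\cite{KK}. The metric $\tau$ on $\R^n$ is complete, and the Bakry-\'Emery Ricci tensor of $(\R^n,\tau,\eta)$ is $\frac14N+\frac12(\tau+\tau H\tau)$; see~\cite{Kol,KK}. The Riemannian form of~\eqref{eq:BL}, in which this tensor takes the place of $D^2V$ (see e.g.~\cite{KM}), therefore gives
\[
\Var u\le4\,\E\,(N+2\tau)^{-1}\nabla u\cdot\nabla u .
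\]
The logarithmic mean dominates the geometric mean, so~\eqref{eq:DK} shows that $|\partial_v\log\tau|^2\le Nv\cdot v$ for all $v\in\R^n$. We sum the last display over the entries of $\log\tau$, and use that $(G^{-1})_{kk}\ge1/G_{kk}$ for a matrix $G>0$. In an eigenbasis of $\tau$, this gives
\[
\Var(\log\tau)\le4\,\E\Tr\big(N(N+2\tau)^{-1}\big)\le4\,\E\sum_k\frac{N_{kk}}{N_{kk}+2\lambda_k}.
\]
The $k$-th term is at most $N_{kk}$ if $\lambda_k\ge1/2$, and at most $1\le4(\lambda_k-1)^2$ otherwise. Hence $\Var(\log\tau)\le4(\beta+4\Var\tau)\le36\beta$.

Finally, $S(\mu)=\int\Psi^\ast d\mu=n-h(\eta)$. Testing~\eqref{eq:S} with $\chi=|\cdot|^2/2$ thus gives $h(\eta)\ge\frac n2\log(2\pi e)$. By~\eqref{eq:MA}, $h(\mu)=h(\eta)+\E\Tr\log\tau$. As $\E\Tr(\tau\log\tau)\ge\E\Tr(\tau-\Id)=0$, we obtain
\[
\D(\mu)\le-\E\Tr\log\tau\le\E\Tr\big((\tau-\Id)\log\tau\big)\le\sqrt{\Var\tau\cdot\Var(\log\tau)}\le9\beta .
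\]
Together with~\eqref{eq:beta}, this is~\eqref{eq:BLstab}.
\end{proof}

\section{Blaschke-Santal\'o inequality and entropy}

\begin{theorem}\label{thm:stab}
Every centered log-concave density $f$ on $\R^n$ satisfies
\[
\int f^\circ\le(2\pi)^n\,e^{-\D(f)/4}.
\]
Consequently $\delta(f)\ge\D(f)/4$ for every log-concave density $f$.
\end{theorem}

The link between the functional $S$ and the Blaschke-Santal\'o inequality is the one used by Fathi~\cite{Fa}. We shall minimize over a compact class of regular densities, a device found in~\cite{NT2}, and perturb the minimizer by one infinitesimal step of Eldan's stochastic localization~\cite{Eld}. Under such a step $\D$ decreases by a square of third moments (compare~\cite{KL}). The point is that $S-h$ decreases by at least a quarter of that amount.

\begin{proof}
By Fact~\ref{fact}(b) we may assume that $f$ is regular. Fix $0<\alpha<1/4$ and consider the affine invariant functional
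\[
\Theta(\mu)=S(\mu)+n\log(2\pi)-h(\mu)-\alpha\D(\mu).
\]
The choice $\chi=-\log f$ in~\eqref{eq:S} gives $S(f)\le h(f)-\log\int f^\circ$. So it is enough to prove that $\Theta(f)\ge0$.

Given constants $(C_k)_{k\ge2}$ with $C_2\ge1$, let $\mathcal K$ be the set of smooth densities $e^{-V}$ for which there is a matrix $P>0$ such that, everywhere,
\[
D^2V\ge P\qquad\text{and}\qquad|D^kV(v,\dots,v)|\le C_k(Pv\cdot v)^{k/2}\quad(k\ge2,\ v\in\R^n).
\]
Choose the $C_k$ so that $f\in\mathcal K$. The class $\mathcal K$ is stable under invertible affine maps. It is also stable under adding a convex quadratic polynomial to $V$ and renormalizing: one adds the Hessian of the polynomial to $P$.

Let us check that $\Theta$ attains its minimum on $\mathcal K$. We may restrict to centered densities with $P=\Id$. These obey uniform Gaussian bounds and form, by Arzel\`a-Ascoli, a compact set on which $h$ and $\D$ are continuous. Suppose $\mu_j\to\mu$ in this set. The functions $\Psi_j$ of Fact~\ref{fact}(c) have uniform two-sided Hessian bounds, and the $e^{-\Psi_j}$ are centered densities. So a subsequence converges locally uniformly to some $\Psi_\infty\in\mathcal U$ with $\int e^{-\Psi_\infty}=1$. Along it,
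$S(\mu_j)=\int\Psi_j^\ast\,d\mu_j\to\int\Psi_\infty^\ast\,d\mu\ge S(\mu)$.
Thus $\Theta$ is lower semi-continuous, and a minimizer $\mu$ exists. We put $\mu$ in isotropic position and use the notation of Section~2.

Fix a unit vector $\theta$, and write $x_\theta=x\cdot\theta$, $y_\theta=y\cdot\theta$ and $T=\E\,x_\theta\,x\otimes x$. Let $\mu_\varepsilon\in\mathcal K$ be the density proportional to $e^{\varepsilon x_\theta-\varepsilon^2x_\theta^2/2}\mu$. Since $e^{w-w^2/2}=1+w+O(|w|^3)$ on $\R$, the normalizing constant is $1+O(\varepsilon^3)$, and
\[
\int u\,d\mu_\varepsilon=\E\,u(x)+\varepsilon\,\E\,x_\theta u(x)+O(\varepsilon^3)
\]
for $u$ of polynomial growth. So $\mu_\varepsilon$ has barycenter $m_\varepsilon=\varepsilon\theta+O(\varepsilon^3)$ and covariance $\Id+\varepsilon T-\varepsilon^2\theta\otimes\theta+O(\varepsilon^3)$. Writing $\simeq$ for equality up to a term linear in $\varepsilon$ and a term $o(\varepsilon^2)$, we find
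\begin{equation}\label{eq:varhD}
h(\mu_\varepsilon)\simeq h(\mu)-\frac{\varepsilon^2}2,\qquad\D(\mu_\varepsilon)\simeq\D(\mu)-\frac{\varepsilon^2}4|T|^2 .
\end{equation}

Let $A$ be a symmetric matrix and $q(x)=\frac12(Ax\cdot x-\Tr A)$. We also regard $q$ as a function of $y$; then $\E q=0$, $\Gamma(q,u)=Ax\cdot\nabla u$ and $\Gamma(q)=\tau Ax\cdot Ax$. For small $\varepsilon$ the function $\chi_\varepsilon=\Psi^\ast+\varepsilon q$ belongs to $\mathcal U$, and
\[
\chi_\varepsilon^\ast(y)=\Psi(y)-\varepsilon q+\frac{\varepsilon^2}2\Gamma(q)+o(\varepsilon^2).
\]
The first two $\varepsilon$-derivatives of $\chi_\varepsilon^\ast$ are $O(1+|y|^2)$ and $e^{-\chi_\varepsilon^\ast}$ has a Gaussian bound, uniformly for small $\varepsilon$. We may therefore expand under the integral sign:
\[
S(\mu_\varepsilon)\le\int\chi_\varepsilon\,d\mu_\varepsilon-\log\int e^{-\chi_\varepsilon^\ast+m_\varepsilon\cdot y}
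\simeq S(\mu)+\frac{\varepsilon^2}2\Big(2\E\,x_\theta q+\E\,\Gamma(q)-\E(q+y_\theta)^2\Big).
\]
Put $z=y_\theta-x_\theta$. As $\E\,x_\theta y_\theta=\E\,x_\theta^2=1$, the last bracket equals $\E\,\Gamma(q)-\E(q+z)^2-1$. With~\eqref{eq:varhD}, the inequality $\Theta(\mu_\varepsilon)+\Theta(\mu_{-\varepsilon})\ge2\Theta(\mu)$ now gives
\begin{equation}\label{eq:second}
\E(q+z)^2\le\E\,\Gamma(q)+\frac\alpha2|T|^2 .
\end{equation}

We bound the left-hand side from below by comparing $q+z$ with $-Lq$. By~\eqref{eq:Ltau}, $Lq=\Tr(A\tau)-2q-\Tr A$. Hence
\begin{align*}
\E(Lq)^2&=-\E\,\Gamma(q,Lq)=2\E\,\Gamma(q)-\E\,Ax\cdot\nabla\Tr(A\tau),\\
\E\,\Gamma(q)&=\E\dv(A\tau Ax)=\E\,Ax\cdot\nabla\Tr(A\tau)+\E\Tr(\tau A\tau A).
\end{align*}
By~\eqref{eq:Letwin}, it follows that $\E(Lq)^2\le\E\,\Gamma(q)+2|A|^2$. Moreover $\E\,\Gamma(q,y_\theta)=\E\,Ax\cdot\theta=0$ and $\E\,\Gamma(q,x_\theta)=\E\,qx_\theta=\frac12\Tr(TA)$. Therefore
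\[
\E(q+z)^2\ge-2\E(q+z)Lq-\E(Lq)^2\ge\E\,\Gamma(q)-\Tr(TA)-2|A|^2 .
\]
For $A=-T/4$, this and~\eqref{eq:second} give $\frac18|T|^2\le\frac\alpha2|T|^2$, so $T=0$. Then~\eqref{eq:second} with $A=0$ gives $z=0$. Since $\theta$ was arbitrary, $\nabla\Psi(y)=y$, and $\mu=\eta$ is the standard Gaussian density. In that case $S(\mu)=n-h(\mu)$ and $\Theta(\mu)=0$. Thus $\Theta(f)\ge0$.
\end{proof}

For a convex body $K$, let $L_K=(\det\Cov K)^{1/2n}\vol(K)^{-1/n}$ be its isotropic constant, where $\Cov K$ is the covariance of the uniform distribution on $K$.

\begin{corollary}\label{cor}
Let $K\subset\R^n$ be a convex body with barycenter $0$. There is a centered ellipsoid $\mathcal E$ of the same volume such that
\[
\frac{\vol(K)\vol(K^\circ)}{\vol(B_2^n)^2}\le\Big(\frac{L_{B_2^n}}{L_K}\Big)^{n/4}\le\exp\Big(-\frac18\,\frac{\vol(K\triangle\mathcal E)^2}{\vol(K)^2}\Big).
\]
Also, for every probability density $f$ on $\R^n$, log-concave or not, there is a Gaussian density $\gamma$ with $\|f-\gamma\|_{L^1}^2\le12\,\delta(f)$.
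\end{corollary}

\begin{proof}
Let $f_K$ be the density proportional to $e^{-\|\cdot\|_K^2/2}$. Polar coordinates show that $f_K$ is centered, that $\D(f_K)=n\log(L_K/L_{B_2^n})$, and that $(2\pi)^{-n}\int f_K^\circ$ is the left-hand side above. This gives the first inequality. The Gaussian density with the same mean and covariance as $f_K$ is $f_{\mathcal E'}$ for a centered ellipsoid $\mathcal E'$. Let $\mathcal E$ be the dilate of $\mathcal E'$ of volume $\vol(K)$. The images of $f_K$ and $f_{\mathcal E'}$ under $x\mapsto x/|x|$ are at $L^1$ distance $\vol(K\triangle\mathcal E)/\vol(K)$. The second inequality then follows from Pinsker's inequality $\|f_K-f_{\mathcal E'}\|_{L^1}^2\le2\D(f_K)$.

For the last claim we may assume $M(f)>0$. Then $0$ is interior to $\{f^\circ>0\}$. Otherwise this convex set lies in a half-space $\{e\cdot y\ge0\}$, and translating $f$ to infinity in the direction $e$ gives $M(f)=0$. So $g=f^{\circ\circ}\ge f$ is log-concave and integrable, and $g^\circ=f^\circ$. With $p=1/\int g$ we have
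\[
\delta(f)=\delta(pg)+\log(1/p),\qquad\|f-pg\|_{L^1}\le2(1-p)\le2\sqrt{\log(1/p)}.
\]
By Theorem~\ref{thm:stab} and Pinsker's inequality, $pg$ is within $\sqrt{8\delta(pg)}$ of a Gaussian density. The triangle and Cauchy-Schwarz inequalities conclude the proof.
\end{proof}

\section{Blaschke-Santal\'o deficit and Heat flow}

We come to the main result.

\begin{theorem}\label{thm:flow}
There are universal constants $c,C>0$ with the following property. Let $f$ be a log-concave density on $\R^n$, let $\sigma^2$ be the largest eigenvalue of $\Cov f$, let $t\ge0$, and put $r=\sigma^2/(\sigma^2+2t)$. Then
\begin{enumerate}
\item[(i)] $\delta(P_tf)\le r^c\,\delta(f)$;
\item[(ii)] $\delta(P_tf)\le Cr^3\,\delta(f)$, and $\delta(P_tf)\le Cr^4\,\delta(f)$ if $f$ is even.
\end{enumerate}
In particular $t\mapsto M(P_tf)$ is strictly increasing unless $f$ is Gaussian, and the only $L^1$-local maximizers of $M$ among log-concave densities are Gaussian.
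\end{theorem}

Part (i) comes from the next inequality, which plays for $\delta$ the role that the logarithmic Sobolev inequality plays for the entropy.

\begin{proposition}\label{prop:LS}
Let $f=e^{-\phi}$ be a regular density with $\Cov f\le\sigma^2\Id$, and let $\psi=\phi^\ast$. Assume that the probability density $\nu$ proportional to $e^{-\psi}$ is centered. Then
\[
\delta(f)\le C\sigma^2\int\Big(\Tr(D^2\psi)^{-1}-|y|^2\Big)\,d\nu(y).
\]
\end{proposition}

\begin{proof}
By scaling we may take $\sigma=1$. Put $\Sigma=\Cov\nu$ and $B=\int(D^2\psi)^{-1}d\nu$. The integral in the statement is $\Tr(B-\Sigma)$, and $B\ge\Sigma$ by~\eqref{eq:BL}. Since $\nu$ is centered, $M(f)=\int e^{-\psi}$.

We use the change of variables from the proof of the reverse logarithmic Sobolev inequality in~\cite{CFG}, but keep the remainder. Let $\rho$ be the image of $\nu$ under $\nabla\psi$. It is centered, and
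\[
h(\rho)=h(\nu)+\int\log\det D^2\psi\,d\nu,\qquad
\int\phi\,d\rho=\int(y\cdot\nabla\psi-\psi)\,d\nu=n-h(\nu)+\log M(f).
\]
The relative entropy of $\rho$ with respect to $f$ is $\KL(\rho|f)=\int\phi\,d\rho-h(\rho)$. Hence
\[
\delta(f)+\KL(\rho|f)=2\D(\nu)-\log\det\Sigma+\int\log\det(D^2\psi)^{-1}d\nu .
\]
By Jensen's inequality, and by~\eqref{eq:BLstab} applied to an isotropic image of $\nu$,
\begin{equation}\label{eq:19}
\delta(f)+\KL(\rho|f)\le19\log\frac{\det B}{\det\Sigma}.
\end{equation}

It remains to deal with the small eigenvalues of $\Sigma$. Let $a\in(0,1/2]$ be a constant to be chosen. Let $E$ be the span of the eigenvectors of $\Sigma$ with eigenvalue less than $a$, let $m=\dim E$, and let $\Pi$ be the orthogonal projection onto $E$. Let $\lambda<a$ be the geometric mean of these $m$ eigenvalues; if $m=0$, the terms containing $m$ below are omitted. Since $\Sigma+a\Pi\ge a\,\Id$ and $B\ge\Sigma$, concavity of $\log\det$ gives
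\begin{equation}\label{eq:split}
\log\frac{\det B}{\det\Sigma}\le\log\frac{\det(B+a\Pi)}{\det(\Sigma+a\Pi)}+\log\frac{\det(\Sigma+a\Pi)}{\det\Sigma}\le\frac{\Tr(B-\Sigma)}a+m\log\frac1\lambda .
\end{equation}
We claim that, with $c_1$ independent of $a$,
\begin{equation}\label{eq:gain}
\KL(\rho|f)\ge m\,(c_1\lambda^{-1/2}-3).
\end{equation}
Granting this, choose $a$ so that $19\log(1/u)+3\le c_1u^{-1/2}$ for $0<u\le a$. Then \eqref{eq:19}--\eqref{eq:gain} give $\delta(f)\le(19/a)\Tr(B-\Sigma)$, as required.

To prove~\eqref{eq:gain}, let $X,X'$ be independent with density $f$, and let $p$ be the density of $\Pi(X-X')$ on $E$. It is even and log-concave with covariance at most $2\,\Id$, so $p(0)=\max p\ge e^{-h(p)}\ge(4\pi e)^{-m/2}$. The symmetric convex body $K=\{p\ge e^{-m}p(0)\}$ satisfies $p(0)\vol(K)\le e^m$, whence $\vol(K)^{1/m}\le C$. By log-concavity $p\le p(0)e^{m-m\|\cdot\|_K}$, so
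\[
\int_Ee^{m\|\cdot\|_K/2}\,p\le p(0)\,e^m\,m!\,(2/m)^m\vol(K)\le e^{3m}.
\]
Let $x_0$ be the barycenter of $f$ and $w(x)=\frac m2\|\Pi(x-x_0)\|_K$. Jensen's inequality in $X'$ gives $\int e^wf\le e^{3m}$, and therefore $\KL(\rho|f)\ge\int w\,d\rho-3m$. Since $\rho$ is centered, $\|\Pi x_0\|_K\le\int\|\Pi(x-x_0)\|_K\,d\rho$. Denoting by $v$ the density of the marginal of $\nu$ on $E$, we deduce
\[
\frac4m\int w\,d\rho\ge\int\|\Pi\nabla\psi\|_K\,d\nu\ge\int_E\|\nabla v\|_K\ge m\vol(K^\circ)^{1/m}\,\|v\|_{L^{m/(m-1)}} .
\]
The last step is the anisotropic Sobolev inequality~\cite{Gro}. The Bourgain-Milman inequality~\cite{BM}, $\vol(K)\vol(K^\circ)\ge(c/m)^m$, gives $m\vol(K^\circ)^{1/m}\ge c$. By Jensen's inequality, $\|v\|_{L^{m/(m-1)}}\ge e^{-h(v)/m}\ge(2\pi e\lambda)^{-1/2}$. This proves~\eqref{eq:gain}.
\end{proof}

For part (ii) we use the Kannan-Lov\'asz-Simonovits inequality, proved in~\cite{BaKa,BKL,SZ}: for every isotropic log-concave density $f$ and every locally Lipschitz $u$,
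\begin{equation}\label{eq:KLS}
\Var_fu\le C\int|\nabla u|^2f .
\end{equation}
It is known that a Poincar\'e inequality speeds up the decay of the Fisher information~\cite{FIL}. We apply this principle one derivative higher.

\begin{proposition}\label{prop:rate}
Let $f$ be a regular isotropic density. Put $\kappa=2$ if $f$ is even, and $\kappa=1$ otherwise. There is a universal $t_1$ such that
\[
\delta(Q_tf)\le Ce^{-(4+2\kappa)t}\,\D(f),\qquad\forall t\ge t_1 .
\]
\end{proposition}

\begin{proof}
In this proof, $\E$ and $\Var$ refer to the isotropic density $Q_tf=e^{-\phi_t}$. We write $H=D^2\phi_t$ and $s=(e^{2t}-1)^{-1}$. For a function $u$ of $\lambda>0$ we set $\langle u\rangle=\E\Tr u(H)$, and we put $\ell=-\log\lambda$. Since $Q_tf$ is a mixture of Gaussian densities of covariance $(1+s)^{-1}\Id$, and by integration by parts,
\begin{equation}\label{eq:H}
0<H\le(1+s)\Id,\qquad\E H-\Id=\E(\nabla\phi_t-x)^{\otimes2}\ge0 .
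\end{equation}
In particular $J(t):=\E|\nabla\phi_t-x|^2=\langle\lambda-1\rangle$.

\emph{Step 1: the deficit is controlled by $H$.} The image $\rho$ of $Q_tf$ under $\nabla\phi_t$ is centered. So for every $z$, Jensen's inequality gives
\[
\log\int e^{-\phi_t^\ast(y)-z\cdot y}dy\ge h(\rho)-\int\phi_t^\ast\,d\rho=2h(Q_tf)-n-\langle\ell\rangle .
\]
Thus $\delta(Q_tf)\le2\D(Q_tf)+\langle\ell\rangle$. The Gaussian logarithmic Sobolev inequality reads $2\D(Q_tf)\le J(t)$, and $\lambda-1+\ell\le\ell^2$ on $(0,2]$. Hence, as soon as $s\le1$,
\begin{equation}\label{eq:deltaY}
\delta(Q_tf)\le Y(t):=\langle F\rangle,\qquad F:=\ell^2+48\,\ell_+^3 .
\end{equation}

\emph{Step 2: evolution of $H$.} Differentiating $\partial_t\phi_t=\Delta\phi_t-|\nabla\phi_t|^2+x\cdot\nabla\phi_t-n$ twice in space gives
\[
\partial_tH=\Delta H+(x-2\nabla\phi_t)\cdot\nabla H-2H(H-\Id).
\]
Also $\frac d{dt}\E\,g=\E(\partial_tg+\Delta g-x\cdot\nabla g)$ and $\E(\Delta g-\nabla\phi_t\cdot\nabla g)=0$. We take $g=\Tr u(H)$ with $u\in C^2(0,\infty)$, which is legitimate by Fact~\ref{fact}(a). With~\eqref{eq:DK} we obtain, for all $t>0$,
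\begin{equation}\label{eq:evol}
\frac d{dt}\langle u\rangle=-\E\sum_{i,j,k}u'[\lambda_i,\lambda_j]\,(\partial_kH)_{ij}^2-\langle2\lambda(\lambda-1)u'\rangle .
\end{equation}
For $u=\lambda$ this is $J'=-2J-2\langle(\lambda-1)^2\rangle$. So $J$ decreases, and de Bruijn's identity $\frac d{dt}\D(Q_tf)=-J(t)$ gives, for every $t_0>0$,
\begin{equation}\label{eq:J}
2\int_{t_0}^\infty\langle(\lambda-1)^2\rangle\,dt\le J(t_0)\le\D(f)/t_0 .
\end{equation}
From now on $s\le1$. Let $w_1=\ell$, $w_2=\ell_+^{3/2}$ and $w_3=\ell_+^2$. On $(0,1+s]$ we have $\ell\ge-s$, so
\[
F''=\lambda^{-2}(2+2\ell+288\ell_++144\ell_+^2)\ge2(1-s)(w_1')^2+128(w_2')^2+36(w_3')^2 .
\]
We average this between $\lambda_i$ and $\lambda_j$, and use Jensen's inequality and~\eqref{eq:DK}. Then~\eqref{eq:evol} yields
\begin{equation}\label{eq:Y1}
\begin{split}
-Y'\ge{}&\E\Big(2(1-s)|\nabla w_1(H)|^2+128|\nabla w_2(H)|^2+36|\nabla w_3(H)|^2\Big)\\
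&+\big\langle(4\ell+288\ell_+^2)(1-e^{-\ell})\big\rangle .
\end{split}
\end{equation}

\emph{Step 3: Poincar\'e inequalities.} We claim that for Lipschitz $g$,
\begin{equation}\label{eq:Poinc}
\Var g\le(1+Cs)\,\E|\nabla g|^2,\quad\text{and}\quad\Var g\le(\tfrac12+Cs)\,\E|\nabla g|^2\ \text{ if $f,g$ are even.}
\end{equation}
Evaluate $g$ at $e^{-t}X+\sqrt{1-e^{-2t}}\,Z$, so that $\Var g=\Var_X(\E_Zg)+\E_X\Var_Zg$. By~\eqref{eq:KLS}, the first term is at most $Cs\,\E|\nabla g|^2$. Expansion in Hermite polynomials gives both
\[
\Var_Zg\le\E_Z|\nabla g|^2\qquad\text{and}\qquad\Var_Zg\le\tfrac12\E_Z|\nabla g|^2+\tfrac12|\E_Z\nabla g|^2 .
\]
The former proves the first claim. In the even case, $\E_Z\nabla g$ is an odd function of $X$, hence centered. Its derivative in $X$ is $\sqrt s\,\E_Z(\nabla g\otimes Z)$, whose squared norm is at most $s\,\E_Z|\nabla g|^2$ by Bessel's inequality. So~\eqref{eq:KLS} gives $\E_X|\E_Z\nabla g|^2\le Cs\,\E|\nabla g|^2$, and~\eqref{eq:Poinc} follows.

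\emph{Step 4: the means are negligible.} Put $W=\ell^2+\ell_+^4$. We claim that
\begin{equation}\label{eq:means}
|\E\,w_j(H)|^2\le Cs\,\langle W\rangle,\qquad j=1,2,3 .
\end{equation}
Each of the functions $w_1+\lambda-1$, $w_2$, $w_3$ can be written on $(0,2]$ as $u=v\sqrt W$ with $v^2\le C|\lambda-1|$. As $|\lambda-1|\le2s-(\lambda-1)$ on $(0,1+s]$, \eqref{eq:H} gives $\E\,v(H)^2\le Cs\,\Id$. So for every symmetric $A$,
\[
\Tr\big(A\,\E\,u(H)\big)\le\langle W\rangle^{1/2}\big(\E|v(H)A|^2\big)^{1/2}\le\big(Cs\langle W\rangle\big)^{1/2}|A| ,
\]
that is, $|\E\,u(H)|^2\le Cs\langle W\rangle$. It remains to treat $u=\lambda-1$. By~\eqref{eq:H}, and by~\eqref{eq:Poinc} applied to the centered field $\nabla\phi_t-x$,
\[
|\E H-\Id|^2\le sJ\le Cs\langle(\lambda-1)^2\rangle\le Cs\langle W\rangle .
\]
This proves~\eqref{eq:means}.

\emph{Step 5: conclusion.} Apply~\eqref{eq:Poinc} to the entries of $w_j(H)$, which are even if $f$ is. Since $w_j^2\le W$, \eqref{eq:Y1} and~\eqref{eq:means} give $-Y'\ge\langle G_\kappa\rangle-Cs\langle W\rangle$, where
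\[
G_\kappa=\kappa(2\ell^2+128\ell_+^3+36\ell_+^4)+(4\ell+288\ell_+^2)(1-e^{-\ell}).
\]
Let us check that $G_\kappa\ge(4+2\kappa)F+2\ell_+^4$. As $G_2-G_1\ge2F$, it suffices to take $\kappa=1$. For $\ell\le0$ we use $\ell(1-e^{-\ell})\ge\ell^2$. For $\ell\ge0$, the bounds $1-e^{-\ell}\ge\ell-\ell^2/2$ and $1-e^{-\ell}\ge\ell/(1+\ell)$ give
\[
G_1-6F-2\ell^4\ge\ell^3\Big(34(1+\ell)+\frac{288}{1+\ell}-196\Big)\ge0,
\]
because $34\cdot288>98^2$. Hence there is a universal $t_0>0$ such that, for $t\ge t_0$,
\begin{equation}\label{eq:Y2}
Y'\le-(4+2\kappa-Cs)\,Y-\langle\ell_+^4\rangle\le-\langle\ell_+^4\rangle .
\end{equation}

The quartic term lets us bound $Y(t_0+1)$ without knowing $Y(t_0)$. For $0<\varepsilon\le1$ and $0<\lambda\le2$ we have
\[
4F/\varepsilon\le\ell_+^4+C\varepsilon^{-4}(\lambda-1)^2 .
\]
Indeed, $F\le C(\lambda-1)^2$ when $\ell\le1$, while $4F/\varepsilon\le196\,\ell^3/\varepsilon\le\ell^4+(196/\varepsilon)^4$ when $\ell\ge1$. So by~\eqref{eq:Y2}, the derivative of $(t-t_0)^4Y(t)$ on $(t_0,t_0+1]$ is at most $C\langle(\lambda-1)^2\rangle$. With $t_1=t_0+1$, \eqref{eq:J} then gives $Y(t_1)\le C\D(f)$. Since $\int_{t_1}^\infty s\,dt\le C$, integrating~\eqref{eq:Y2} gives $Y(t)\le Ce^{-(4+2\kappa)t}\D(f)$ for $t\ge t_1$. We conclude by~\eqref{eq:deltaY}.
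\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
By Fact~\ref{fact}(b), it suffices to prove (i) and (ii) for regular $f$. Let $\psi_t=(-\log P_tf)^\ast$. The formula of~\cite[Proposition 2]{CGNT}, valid when $-\log f$ is convex and super-linear, states that
\[
\partial_t\psi_t(y)=|y|^2-\Tr(D^2\psi_t(y))^{-1}.
\]
We have $\log M(P_tf)=\min_zR(t,z)$, where $R(t,z)=\log\int e^{-\psi_t(y)-z\cdot y}dy$. By Fact~\ref{fact}(a), $R$ is smooth for $t>0$ and coercive in $z$, with $D_z^2R>0$. So the minimizer $z(t)$ is smooth, and the density $\nu_t$ proportional to $e^{-\psi_t(y)-z(t)\cdot y}$ is centered. The computation sketched in~\cite[Section 4]{CGNT} is therefore justified, and gives
\[
-\frac d{dt}\delta(P_tf)=\int\Big(\Tr(D^2\psi_t)^{-1}-|y|^2\Big)d\nu_t\ge\frac{\delta(P_tf)}{C(\sigma^2+2t)} .
\]
The inequality is Proposition~\ref{prop:LS} for $P_tf(\cdot-z(t))$. Integrating, we obtain (i).

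By (i), affine invariance and Fact~\ref{fact}(b), adding an independent Gaussian vector, degenerate or not, cannot increase $\delta$. Let $\Sigma=\Cov f\le\sigma^2\Id$. In law, $X+\sqrt{2t}\,Z$ is the sum of $X+\sigma^{-1}\sqrt{2t}\,\Sigma^{1/2}Z$ and an independent Gaussian vector. The density of the former is an affine image of $Q_u\tilde f$, where $\tilde f$ is an isotropic image of $f$ and $e^{-2u}=r$. Hence $\delta(P_tf)\le\delta(Q_u\tilde f)$. For $u\ge t_1$, (ii) follows from Proposition~\ref{prop:rate} and Theorem~\ref{thm:stab}. For $u\le t_1$ it follows from (i), after enlarging $C$.

Finally, let $f$ be any log-concave density that is not Gaussian. The Fourier transform shows that no $P_tf$ is Gaussian, so $\delta(P_tf)>0$ by Theorem~\ref{thm:stab}. Then (i), applied to each $P_tf$, gives strict monotonicity. As $P_tf\to f$ in $L^1$ when $t\to0$, $f$ is not a local maximizer.
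\end{proof}

\section{Remarks on sharpness}

We work on $\R$, with $\gamma$ the standard Gaussian density. Since $\delta$ and $\D$ are additive under tensor products, the examples extend to all dimensions.

The exponents in Theorem~\ref{thm:flow}(ii) cannot be increased. Let $p_k$ be the Hermite polynomial of degree $k$, and let $f$ be an isotropic log-concave density with $\int p_kf\ne0$. One can take an exponential density for $k=3$, and a uniform one, which is even, for $k=4$. By the Cauchy-Schwarz inequality,
\[
e^{-2kt}\Big(\int p_kf\Big)^2=\Big(\int p_k\,(Q_tf-\gamma)\Big)^2\le C\int\big(\sqrt{Q_tf}-\sqrt\gamma\big)^2\le C\,\D(Q_tf).
\]
With Theorem~\ref{thm:stab} this gives $\delta(P_tf)\ge c\,r^k$ for all $t$.

The constant $1/4$ in Theorem~\ref{thm:stab} cannot be replaced by a number larger than $1$. For $f_a(x)=x_+^{a-1}e^{-x}/\Gamma(a)$, with $\Gamma$ now Euler's function, one computes $M(f_a)=\Gamma(a)^2e^{2a-1}(a-1)^{1-a}a^{-a}$. Stirling's formula then gives $\delta(f_a)\sim\D(f_a)\sim1/(3a)$ as $a\to\infty$.

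Although monotonicity holds without log-concavity~\cite{NT,CFL}, Theorem~\ref{thm:flow} does not. For large $R$, the even density
\[
f=(1-R^{-2})\gamma+\tfrac12R^{-2}\big(\gamma(\cdot-R)+\gamma(\cdot+R)\big)
\]
has variance $2$, and $f^\circ(y)\ge e^{-R|y|-y^2/2}$. So $\delta(f)\le\log R+O(1)$. For fixed $t$, evaluating $P_tf$ at $0$ and $\pm R$ gives $(P_tf)^\circ(y)\le C_t\min\{1,R^2e^{-R|y|}\}$. Hence $\delta(P_tf)\ge\log R-\log\log R-O_t(1)$, and $\delta(P_tf)/\delta(f)\to1$ as $R\to\infty$.

\section*{Appendix: proof of Fact~\ref{fact}}

(a) The first claim follows by differentiating $D^2\phi^\ast=(D^2\phi)^{-1}\circ\nabla\phi^\ast$. Let $f=e^{-\phi}$ be regular with $D^2\phi\ge a\,\Id$, and put $\phi_t=-\log P_tf$. Then $D^2\phi_t\ge a(1+2at)^{-1}\Id$ by~\cite{BL}. The derivatives of $\phi_t$ at $x$ are linear combinations of joint cumulants of the quantities $D^j\phi(\xi)$, $j\ge1$, where $\xi$ has density proportional to $e^{-\phi(\xi)-|x-\xi|^2/4t}$. These quantities are Lipschitz in $\xi$, and the potential of this density has Hessian at least $a\,\Id$. By Gaussian concentration, the cumulants of order at least $2$ are bounded uniformly in $x$ and $t$. In a derivative of order $k\ge2$, the only other term is the mean of $D^k\phi(\xi)$, which is bounded too.

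(b) For any log-concave density $f$ and $t>0$, the derivatives of $\log P_tf(x)+|x|^2/4t$ are cumulants of $\xi/2t$, with $\xi$ as above. The potential of $\xi$ has Hessian at least $\Id/2t$, so those of order at least $2$ are bounded. Hence the functions $e^{-|x|^2/k}P_{1/k}f(x)$, once normalized, are regular densities, and they tend to $f$ in $L^1$.

If log-concave densities $f_k$ tend to $f$ in $L^1$, they converge locally uniformly off the boundary of the support of $f$ and admit a common exponentially decaying bound~\cite{CS}. Moments and entropies thus converge. If $z$ is interior to the support, as the barycenter is, the functions $f_k(\cdot+z)$ are eventually bounded below on a fixed ball around $0$. Their polars then admit a common exponentially decaying bound, and converge almost everywhere to $f(\cdot+z)^\circ$ (see~\cite[Lemma 3.2]{AKM}). So the convex functions $z\mapsto\int f_k(\cdot+z)^\circ$ converge in the interior of the support. Their limit is strictly convex and attains its infimum in this open set, at the Santal\'o point~\cite{AKM}. Therefore the infima converge, and $\delta(f_k)\to\delta(f)$.

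(c) Existence and the variational property are due to Cordero-Erausquin and Klartag~\cite{CEK}. We give an argument that also provides the bounds. Caffarelli's theorem~\cite{Caf} says that the Brenier map from $e^{-U_1}$ to $e^{-U_2}$ is $\sqrt{b'/a'}$-Lipschitz when $D^2U_1\le b'\Id$ and $D^2U_2\ge a'\Id$. Let $\mathcal C$ be the set of convex $\Psi$ with $b^{-1}\Id\le D^2\Psi\le a^{-1}\Id$ and $\min\Psi=\Psi(0)=0$. It is convex, and compact for locally uniform convergence.

For $\Psi\in\mathcal C$, let $\nabla\Phi$ be the Brenier map from $e^{-\Psi}/\int e^{-\Psi}$ to $\mu$, and let $y_0$ be the minimum point of $\Phi$. Caffarelli's theorem, applied to $\nabla\Phi$ and to its inverse, shows that $\Phi(\cdot+y_0)-\Phi(y_0)\in\mathcal C$. This self-map of $\mathcal C$ is continuous, by compactness and uniqueness of Brenier maps, so it has a fixed point $\Psi$ by the Schauder-Tychonoff theorem. There $\nabla\Phi=\nabla\Psi(\cdot-y_0)$. Since $\mu$ is centered,
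\[
0=\int\big(\nabla\Psi(y)-\nabla\Psi(y-y_0)\big)\cdot y_0\;e^{-\Psi(y)}dy\ge\frac{|y_0|^2}b\int e^{-\Psi},
\]
so $y_0=0$. We then translate $\Psi$ and add a constant to make $e^{-\Psi}$ a centered probability density.

In view of the Hessian bounds, \eqref{eq:MA} is a concave, uniformly elliptic equation whose right-hand side has gradient $O(1+|y|)$. The interior $C^{2,\alpha}$ estimate~\cite{CC}, followed by Schauder estimates on unit balls, shows that $\Psi$ is smooth with derivatives of polynomial growth.

Finally, let $\chi\in\mathcal U$ and $\chi_u=(1-u)\Psi^\ast+u\chi$ for $u\in[0,1]$. The function $(u,y)\mapsto\chi_u^\ast(y)$ is convex, so $u\mapsto\log\int e^{-\chi_u^\ast}$ is concave by Pr\'ekopa's theorem. It vanishes at $u=0$, where its derivative is $\int(\chi-\Psi^\ast)\,d\mu$. Hence $\log\int e^{-\chi^\ast}\le\int(\chi-\Psi^\ast)\,d\mu$, which is the minimality of $\Psi^\ast$. \qed

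\end{document}
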